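\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ex}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}

\title{A sharp threshold for sampling and counting list-edge colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kahn proved that a graph of maximum degree $\Delta$ can be edge colored from any lists of size $(1+o(1))\Delta$, and Iliopoulos and Sinclair showed how to find such a coloring in polynomial time. We show that sampling and approximately counting these colorings have a different threshold, located at $4\Delta/3$. With lists of size $(4/3+\epsilon)\Delta$, both tasks take polynomial time as soon as $\Delta$ is at least logarithmic in the size of the graph and the inverse of the error. With lists of size $(4/3-\epsilon)\Delta$, both are NP-hard, for constant as well as for growing $\Delta$, and even on bipartite graphs. The algorithm works well below $2\Delta$, where the Glauber dynamics ceases to be ergodic and spatial mixing fails.
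\end{abstract}

\section{Introduction}

An instance of \emph{list-edge coloring} consists of a loopless multigraph $G=(V,E)$ and a list $L(e)$ of colors for each edge. A \emph{coloring} gives every edge a color from its list, so that edges with a common endpoint get different colors. We write $m$ for the number of edges and $\Delta$ for the maximum degree.

Up to lower order terms, it is known how long the lists must be for a coloring to exist, and for one to be found efficiently. Let $\chi_e^*(G)$ denote the fractional chromatic index, which is at most $\Delta+1$ for simple graphs. The existential part of the following theorem is due to Kahn, and the algorithm to Iliopoulos and Sinclair.

\begin{theorem}[\cite{Kahn,IS}]\label{thm:search}
Fix $\epsilon>0$. If $\Delta$ is large enough and every list has at least $(1+\epsilon)\chi_e^*(G)$ colors, then a coloring exists and can be found in expected polynomial time.
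\end{theorem}

In this paper we ask how long the lists must be if we want a \emph{uniformly random} coloring, or an estimate of the number of colorings. (Exact counting is \#P-hard even without lists~\cite{CG}.)

The standard sampler is the Glauber dynamics, which recolors one random edge at a time. For simple graphs, Abdolazimi, Liu and Oveis Gharan~\cite{ALO} proved rapid mixing with about $10\Delta/3$ colors, and Wang, Zhang and Zhang~\cite{WZZ} with lists of size $(2+o(1))\Delta$. Recently Haqi~\cite{Haqi} reached $2\Delta+3$ colors for every fixed $\Delta$. This is essentially the limit for worst-case mixing, since with fewer than about $2\Delta$ colors the dynamics can be reducible (see~\cite{WZZ}). Moreover, Chen, Wang, Zhang and Zhang~\cite{CWZZ} showed that weak spatial mixing fails on trees with fewer than $2\Delta-1$ colors, and they left open whether $2\Delta$ is the threshold for efficient sampling.

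Thus there are two natural candidates for the threshold: $\Delta$, where colorings appear, and $2\Delta$, where correlations start to decay. We show that for list-edge coloring the answer is neither.

\begin{theorem}\label{thm:alg}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $0<\delta\le 1/3$ and $\Delta\ge C\log(m/\delta)$. Let $G$ be a multigraph with $m$ edges, maximum degree at most $\Delta$ and multiplicity at most $\Delta/C$, in which every list has at least $(4/3+\epsilon)\Delta$ colors. Then:
\begin{enumerate}[(a)]
\item a coloring can be sampled within total variation distance $\delta$ of the uniform distribution using $O(m^2\log(m/\delta))$ single-edge updates;
\item the number of colorings can be estimated within a factor $1\pm\delta$, with probability at least $3/4$, in time polynomial in the input size and $1/\delta$.
\end{enumerate}
\end{theorem}

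Since $\Delta$ only needs to be an upper bound on the degrees, the theorem applies to every simple graph with lists of size $(4/3+\epsilon)\Delta+O(\log(m/\delta))$.

\begin{theorem}\label{thm:hard}
Consider simple bipartite graphs.
\begin{enumerate}[(a)]
\item Fix $\Delta$ and an even integer $q$ with $\Delta\le q\le 4(\Delta-3)/3$. For some $\kappa>0$, it is NP-hard to approximate the number of colorings within a factor $\ee^{\kappa m}$ on instances with maximum degree $\Delta$ and lists of size $q$.
\item Fix $1<\alpha<4/3$. It is NP-hard to approximate the number of colorings within a factor $2$ on instances with maximum degree $\Delta\ge(\log m)^2$ and lists of size at least $\alpha\Delta$.
\end{enumerate}
In both cases, no polynomial time algorithm samples a coloring within total variation distance $1/2$ of the uniform distribution unless $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}

Together, the two theorems identify a computational phase transition.

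\begin{corollary}
Fix $\alpha>1$, and consider simple graphs with $\Delta\ge(\log m)^2$ and lists of size at least $\alpha\Delta$. If $\alpha>4/3$, then colorings can be sampled and counted in randomized polynomial time, to within any prescribed inverse polynomial error. If $\alpha<4/3$, then neither is possible unless $\mathrm{NP}=\mathrm{RP}$.
\end{corollary}

In particular, Theorem~\ref{thm:search} has no counting analogue. The instances of Theorem~\ref{thm:hard} are even colorable by Galvin's theorem~\cite{Galvin}, so the hardness does not come from deciding whether a coloring exists. A gap between searching and counting is also known in the setting of the Lov\'asz Local Lemma~\cite{BGGGS}. The best known example of a sharp threshold is the hard-core model~\cite{Weitz,Sly}, where the transition occurs exactly when correlation decay on trees fails. Here it occurs well beyond that point.

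We note the limits of our results. The algorithm needs $\Delta\ge C\log(m/\delta)$, so it is not a fully polynomial approximation scheme for graphs of bounded degree, and it does not cover multiplicities comparable to $\Delta$. We do not determine the threshold in those two cases. The hardness proof uses different lists on different edges in an essential way, and says nothing about ordinary edge coloring.

\subsection{Technical Overview}

The constant $4/3$ marks the point at which colors can become \emph{scarce}. Suppose a vertex has about $\Delta$ children, joined to it by edges with a common list of $q$ colors. Suppose that half of these colors are missing at each child only with a small probability $y$, while the other half are not used at the children at all. In a random coloring the parent then uses nearly all colors of the second half. A short calculation shows that each of them is missing at the parent with probability about $y\,(q-\Delta)/(\Delta-q/2)$. This is less than $y$ exactly when $q<4\Delta/3$. Iterating, we obtain a tree that in effect forbids $q/2$ colors at its root. Two such trees shrink the list of an edge to constant size, and hardness follows.

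For the algorithm we must show that no other construction does better. We prove a maximum principle for the mean-field equations of the problem: when $q>4\Delta/3$, every approximate solution leaves each edge a constant fraction of its list. The extremal case of the proof is the tree just described.

It remains to turn this into an algorithm. We add the edges one at a time and run the Glauber dynamics after each addition, so we only need mixing from a warm start. To prove it we erase a small random fraction of the colors, as in the field dynamics of Chen, Feng, Yin and Zhang~\cite{CFYZ}. If every uncolored edge has many available colors, then the remaining partial coloring is locally a small perturbation of a hard-core model on edge--color pairs. Such models can be analyzed through the least eigenvalue of the conflict graph, which is at least $-2$ for the line graph of a simple graph. We take this idea from Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ}, in the form of a Bochner identity~\cite{BCDP,GJM}. Haqi~\cite{Haqi} also uses it for line graphs.

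There is a circularity here. The spectral gap needs many available colors, while the mean-field equations that provide those colors need the concentration that comes from a spectral gap. We break the circle with an auxiliary distribution $\pi$ on \emph{all} partial colorings. Its weights are at least the true ones everywhere, equal to them on well-behaved states, and smooth enough to give a spectral gap unconditionally. We show that $\pi$ is concentrated on well-behaved states. Since its weights dominate the true ones, the same is then true of the distribution we care about.

\subsection{Organization of the Paper}

Section~\ref{sec:background} collects the tools we use. Section~\ref{sec:max} proves the maximum principle. Theorem~\ref{thm:hard} is proved in Section~\ref{sec:hard}, and Theorem~\ref{thm:alg} in Section~\ref{sec:alg}.

\section{Background and Preliminaries}\label{sec:background}

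\subsection{Partial Colorings and the Glauber Dynamics}

Let $\Omega$ be the set of colorings, let $Z=|\Omega|$, and let $\mu$ be the uniform distribution on $\Omega$. A \emph{partial coloring} $\tau$ is a coloring of a subset of the edges, viewed as a set of pairs $x=(e,c)$. We write $U=U(\tau)$ for the set of uncolored edges and $d_u=d_u(\tau)$ for the number of them at the vertex $u$. A color is \emph{missing} at $u$ if no edge at $u$ has it. For distinct vertices $u,v$ and a set $\Lambda$ of colors, $A_{uv}^\Lambda(\tau)$ is the number of colors in $\Lambda$ missing at both $u$ and $v$. For an edge $e=uv$ we put $A_e=A_{uv}^{L(e)}$. If $e$ is uncolored, we call these $A_e$ colors \emph{available} for $e$.

A step of the Glauber dynamics uncolors a uniformly random edge and gives it a uniformly random available color. Its transition matrix $\cP$ is an average of orthogonal projections in $L^2(\mu)$. Let $\Var_e f$ be the variance of $f$ given the colors of all edges other than $e$, and put
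\[
\cD(f)=\sum_e \ex_\mu[\Var_e f]=|E|\cdot\langle f,(I-\cP)f\rangle_\mu .
\]
The following facts about long lists are standard.

\begin{lemma}\label{lem:easy}
Suppose each edge is adjacent to at most $d$ others and each list has at least $3d+1$ colors. Then, for every $f$ and for $\sigma\sim\mu$, we have $\Var_\mu f\le2\cD(f)$ and $\sum_e\Var_\mu\bigl(\ex[f\mid\sigma(e)]\bigr)\le2\Var_\mu f$.
\end{lemma}

\begin{proof}
Changing the color of one edge changes the update distribution of an adjacent edge by at most $1/(2d+1)$ in total variation. By path coupling~\cite{BD}, $\cP$ contracts Hamming distance by a factor $1-1/(2|E|)$. Its spectral gap is therefore at least $1/(2|E|)$ \cite[Theorem~13.1]{LP}, which is the first claim.

Now let $f_e=\ex[f\mid\sigma(e)]-\ex f$ and $s=\sum_e\ex f_e^2$. The first claim gives $\Var(\sum_e f_e)\le2s$. Hence $s^2=\operatorname{Cov}(f,\sum_ef_e)^2\le2s\Var f$.
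\end{proof}

\subsection{A Criterion for a Spectral Gap}

Let $\pi$ be a strictly positive distribution on a finite family of sets that is closed under taking subsets. Call $x\notin\tau$ \emph{addable} at $\tau$ if $\tau+x$ is in the family. For addable $x,x'$ put
\[
r_x=\frac{\pi(\tau+x)}{\pi(\tau)},\qquad
R_{xx'}=\frac{\pi(\tau+x+x')\,\pi(\tau)}{\pi(\tau+x)\,\pi(\tau+x')},
\]
where $R_{xx'}=0$ if $x=x'$ or if $\tau+x+x'$ is not in the family. The next lemma is a form of the criterion of~\cite{CCCYZ}. For completeness we include its proof by the Bochner method~\cite{BCDP,GJM}.

\begin{lemma}\label{lem:bochner}
Suppose that for every $\tau$, and every real vector $z$ indexed by the elements addable at $\tau$,
\begin{equation}\label{eq:curv}
\sum_{x,x'}(1-R_{xx'})z_xz_{x'}\ge-\frac12\sum_x\frac{z_x^2}{r_x}.
\end{equation}
Then $\Var_\pi f\le2\,\ex_\pi\sum_{x\in\tau}(f(\tau)-f(\tau-x))^2$ for every $f$.
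\end{lemma}

\begin{proof}
Consider the chain that deletes each element at rate $1$ and adds each addable $x$ at rate $r_x$. It is irreducible and reversible for $\pi$. Write $f_x=f(\tau+x)-f(\tau)$, and let $f_{xx'}$ be the corresponding second difference. The generator sends $f$ to $f^+-f^-$, where $f^+=\sum_xr_xf_x$ and $f^-=\sum_{x\in\tau}(f(\tau)-f(\tau-x))$. The Dirichlet form is
\[
\mathcal E(f)=\ex\sum_xr_xf_x^2=\ex\sum_{x\in\tau}(f(\tau)-f(\tau-x))^2 .
\]
Put $r_{xx'}=r_xr_{x'}R_{xx'}$. Reindexing each sum by the state from which the elements have been deleted gives
\[
\ex(f^-)^2=\mathcal E(f)+\ex\sum_{x,x'}r_{xx'}(f_x+f_{xx'})(f_{x'}+f_{xx'}),\qquad
\ex f^+f^-=\ex\sum_{x,x'}r_{xx'}f_x(f_{x'}+f_{xx'}).
\]
Therefore
\[
\ex(f^+-f^-)^2=\mathcal E(f)+\ex\sum_{x,x'}r_{xx'}f_{xx'}^2+\ex\sum_{x,x'}(r_xr_{x'}-r_{xx'})f_xf_{x'}\ge\tfrac12\mathcal E(f),
\]
by~\eqref{eq:curv} with $z_x=r_xf_x$. Applied to an eigenfunction, this shows that the spectral gap is at least $1/2$.
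\end{proof}

To verify~\eqref{eq:curv} we will use Schur's test: a matrix whose absolute row sums are at most $s$ and whose absolute column sums are at most $s'$ has operator norm at most $\sqrt{ss'}$.

\subsection{The Cluster Expansion}

Consider a finite set of \emph{polymers} with real weights $w(\gamma)$ and a symmetric, reflexive incompatibility relation $\nsim$. Let $\Xi$ be the sum, over all sets of pairwise compatible polymers, of the product of their weights. Below, $\Gamma=(\gamma_1,\dots,\gamma_k)$ ranges over nonempty tuples of polymers. Its Ursell coefficient $\varphi(\Gamma)$ depends only on the incompatibilities among its entries.

\begin{theorem}[{\cite{KP}; \cite[Proposition~5.3 and Theorem~5.4]{FV}}]\label{thm:cluster}
Suppose $|w|\le\bar w$, and that some function $a>0$ satisfies $\sum_{\gamma'\nsim\gamma}\bar w(\gamma')\ee^{a(\gamma')}\le a(\gamma)$ for all $\gamma$. Then $\log\Xi=\sum_\Gamma\varphi(\Gamma)\prod_iw(\gamma_i)$, and for every polymer $\gamma$,
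\[
\sum_{\Gamma\ni\gamma}|\varphi(\Gamma)|\prod_i\bar w(\gamma_i)\le\bar w(\gamma)\ee^{a(\gamma)} .
\]
\end{theorem}

We also need two standard counting facts. First, for a connected graph, the sum of $(-1)^{\#\text{edges}}$ over its connected spanning subgraphs is at most the number of spanning trees in absolute value~\cite{Penrose}. Second, in a graph of maximum degree $d$, each vertex lies in at most $(\ee d)^j$ subtrees with $j$ edges.

\section{A Maximum Principle for the Mean-Field Equations}\label{sec:max}

In the following lemma, $y_{uc}$ plays the role of the probability that color $c$ is missing at $u$, and $\nu_{ec}$ that of the probability that $e$ receives $c$. Colors range over a finite palette that contains all the lists.

\begin{lemma}\label{lem:max}
For every $\epsilon>0$ there are $\xi,\beta\in(0,1)$ with the following property. Let $G$ be a multigraph of maximum degree at most $\Delta$, with lists of size at least $(4/3+\epsilon)\Delta$. Let $y_{uc}\in(0,1]$ and $b_e>0$. For $e=uv$ put $\nu_{ec}=y_{uc}y_{vc}/b_e$ if $c\in L(e)$, and $\nu_{ec}=0$ otherwise. Suppose that for all $e$, $u$ and $c$,
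\begin{equation}\label{eq:mf}
\sum_{c'}\nu_{ec'}\le1+\xi,\qquad
\frac{1-y_{uc}}{1+\xi}\le\sum_{e'\ni u}\nu_{e'c}\le(1+\xi)(1-y_{uc}).
\end{equation}
Then $\sum_{c\in\Lambda}y_{uc}y_{vc}\ge4\beta\Delta$ for all vertices $u,v$ and every set $\Lambda$ of at least $(4/3+\epsilon)\Delta$ colors.
\end{lemma}

\begin{proof}
Since $1/(4/3+\epsilon)<3/4$, we can choose $\rho\in(1/2,1)$ and then $\xi$ so that
\[
\frac{(1+\xi)^2}{4/3+\epsilon}\le1-\frac1{4\rho},\qquad(1+\xi)^2\rho<1 .
\]
Put $q=\lceil(4/3+\epsilon)\Delta\rceil$, $s=q/(4\rho)$ and $\gamma=(1-\rho)/8$. By~\eqref{eq:mf}, every vertex $u$ satisfies
\begin{equation}\label{eq:load}
\sum_c(1-y_{uc})\le(1+\xi)^2\Delta\le q-s .
\end{equation}
Hence the numbers $y_{uc}$ sum to at least $s$ over any $q$ colors. Define
\[
P=q+\max_u\sum_c\Bigl(\frac1{y_{uc}}-1\Bigr).
\]
If $|\Lambda|=q$ then $\sum_{c\in\Lambda}1/y_{vc}\le P$, so the Cauchy--Schwarz inequality gives
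\begin{equation}\label{eq:cs}
\Bigl(\sum_{c\in\Lambda}y_{uc}\Bigr)^2\le P\sum_{c\in\Lambda}y_{uc}^2\,y_{vc}.
\end{equation}
In particular $\sum_{c\in\Lambda}y_{uc}y_{vc}\ge s^2/P$. It therefore suffices to show that $P/q$ is bounded in terms of $\epsilon$.

Let $u$ attain the maximum in the definition of $P$, and write $y_c=y_{uc}$. Let $S$ consist of $q$ colors with the smallest values of $y_c$, and let $t=\sum_{c\in S}y_c\ge s$. For an edge $e=uv$, applying~\eqref{eq:cs} to a $q$-subset of $L(e)$ gives $t^2\le P\,b_e\sum_c\nu_{ec}y_c$. Summing over the edges at $u$ and using~\eqref{eq:mf}, we get
\begin{equation}\label{eq:sumb}
\sum_{e\ni u}\frac1{b_e}\le(1+\xi)\frac{P}{t^2}\sum_cy_c(1-y_c).
\end{equation}

Call $c$ \emph{scarce} if $y_c<\gamma$, and let $k$ be the number of scarce colors. By~\eqref{eq:load} we have $k(1-\gamma)\le3q/4$. So $k<q$, and all scarce colors lie in $S$. Again by~\eqref{eq:load},
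\[
\sum_{c\notin S}y_c(1-y_c)\le\sum_{c\notin S}(1-y_c)\le(q-s)-(q-t)=t-s.
\]
The $q-k$ non-scarce colors of $S$ have $\sum y_c\ge t-\gamma q\ge(1-4\gamma)t$. As $(1-4\gamma)^2\ge\rho$, it follows that $\sum_{c\in S}y_c^2\ge\rho t^2/(q-k)$. Since $(2t-s)/t^2\le1/s$, we obtain
\begin{equation}\label{eq:sumy}
\frac1{t^2}\sum_cy_c(1-y_c)\le\frac{2t-s}{t^2}-\frac\rho{q-k}\le\rho\Bigl(\frac4q-\frac1{q-k}\Bigr).
\end{equation}

Finally we bound $P-q=\sum_c(1-y_c)/y_c$. The non-scarce colors contribute at most $q/\gamma$ in total. By~\eqref{eq:mf}, each scarce color contributes at most $(1+\xi)\sum_{e\ni u}1/b_e$. So~\eqref{eq:sumb} and~\eqref{eq:sumy} give
\[
P-q\le\frac q\gamma+(1+\xi)^2\rho P\cdot k\Bigl(\frac4q-\frac1{q-k}\Bigr)
=\frac q\gamma+(1+\xi)^2\rho P\Bigl(1-\frac{(q-2k)^2}{q(q-k)}\Bigr).
\]
The last bracket is at most $1$, and $(1+\xi)^2\rho<1$. Hence $P\le q(1+1/\gamma)/(1-(1+\xi)^2\rho)$, as required.
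\end{proof}

The last step is tight when half of the list is scarce, that is, when $k=q/2$. The next section realizes this case.

\section{Hardness Below the Threshold: Proof of Theorem~\ref{thm:hard}}\label{sec:hard}

Let $q=2k$ satisfy $\Delta\le q\le4(\Delta-3)/3$, and put $d=\Delta-3$.

\subsection{A Tree that Forbids Half of a List}

Let $C_0,C_1,\dots$ be disjoint sets of $k$ colors each. The tree $T_0$ is a single vertex. The root of $T_i$ has $d$ children, each the root of a copy of $T_{i-1}$, and the edges to these children have the list $C_{i-1}\cup C_i$. Let $Z(T_i)$ be the number of colorings of $T_i$. Let $p_i$ be the probability that a given color of $C_i$ is missing at the root in a uniform coloring of $T_i$. By symmetry $p_i$ does not depend on the color, and $p_0=1$.

\begin{lemma}\label{lem:tree}
We have $p_i\le\rho^i$, where $\rho=(q-d)/(d-k+1)<1$. Moreover, $Z(T_i)$ can be computed in time polynomial in $q$ and the size of $T_i$.
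\end{lemma}

\begin{proof}
Suppose exactly $j$ colors of $C_i$ are missing at the root, where $0\le j\le q-d$. Then $d-k+j$ of the root edges use colors from $C_{i-1}$. An edge with a color from $C_i$ is compatible with every coloring of the subtree below it. An edge with a color from $C_{i-1}$ is compatible with a fraction $p_{i-1}$ of them. So the number of such colorings is $d!\,Z(T_{i-1})^dw_j$, where
\[
w_j=\binom kj\binom k{d-k+j}p_{i-1}^{\,d-k+j}.
\]
This gives a recursion for $Z(T_i)$ and for $p_i=\sum_jjw_j/(k\sum_jw_j)$. Furthermore,
\[
(j+1)w_{j+1}=\frac{(k-j)(q-d-j)}{d-k+j+1}\,p_{i-1}w_j\le k\rho\,p_{i-1}w_j .
\]
Summing over $j$ gives $p_i\le\rho p_{i-1}$. Finally, $q\le4d/3$ implies $q-d\le d/3\le d-k$, so $\rho<1$.
\end{proof}

\subsection{The Reduction}

We use the following theorem of Feige~\cite[Proposition~2.1.2]{Feige}. Consider formulas in which each clause has three distinct variables and each variable occurs in exactly five clauses. For some constant $\gamma>0$, it is NP-hard to distinguish satisfiable formulas from those in which every assignment violates at least a $\gamma$-fraction of the clauses. Fix such a formula, with $n$ variables and $5n/3$ clauses.

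\paragraph{The core.}
We first build a graph $H$ with \emph{short lists}. Each variable has a cycle $v_0\cdots v_9$ and ten private colors $a_0,\dots,a_9$, with indices taken modulo $10$. The edge $v_iv_{i+1}$ has the short list $\{a_i,a_{i+1}\}$. If this edge takes $a_{i+1}$, then the next one must take $a_{i+2}$. So the cycle has exactly two colorings. We call the variable \emph{true} if each $v_iv_{i+1}$ has color $a_i$, and \emph{false} otherwise. Thus the cycle leaves $a_{i+1}$ missing at $v_i$ if and only if the variable is true, and leaves $a_{i-1}$ missing at $v_i$ if and only if it is false.

Assign the five occurrences of the variable to $v_0,v_2,v_4,v_6,v_8$. Each clause has a vertex and two private colors $b,b'$, and this vertex is joined to the vertices of its three occurrences. The edge to $v_i$ has the short list $\{b,b',a_{i+1}\}$ if the occurrence is positive, and $\{b,b',a_{i-1}\}$ if it is negative. At least one of the three edges must avoid $b$ and $b'$. Hence, given colorings of the three cycles, the edges of a clause can be colored if and only if the clause is satisfied. The graph $H$ is simple and bipartite, with maximum degree $3$ and $15n$ edges.

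\paragraph{The instance.}
Let $h$ be the least integer with $\rho^h\le q^{-144/\gamma}$. Make each vertex $u$ of $H$ the root of its own copy of $T_h$, using new colors, and let $C_u$ denote the set $C_h$ of this copy. Extend the short list of each edge $uv$ of $H$ to size $q$ by adding colors from $C_u\cup C_v$. The result is a simple bipartite graph of maximum degree $\Delta$ with lists of size $q$. Put $Z_0=Z(T_h)^{|V(H)|}$.

\paragraph{Analysis.}
In a coloring of $H$ from the full lists, call a vertex $u$ \emph{marked} if some edge of $H$ at $u$ has a color from $C_u$. A coloring of $H$ without marked vertices has exactly $Z_0$ extensions to the whole graph. A coloring with $j$ marked vertices has at most $Z_0\,p_h^j$ extensions. Since $H$ has at most $q^{15n}$ colorings, the number of colorings of the whole graph with at least $\gamma n/9$ marked vertices is at most
\begin{equation}\label{eq:marked}
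Z_0\,q^{15n}p_h^{\gamma n/9}\le Z_0\,q^{-n}.
\end{equation}

Now take a coloring with fewer than $\gamma n/9$ marked vertices. Every edge of $H$ colored outside its short list has a marked endpoint, so there are fewer than $\gamma n/3$ such edges. Read off the value of each variable whose cycle contains none of them, and set the other variables arbitrarily. Each of these edges accounts for at most five violated clauses. So the assignment violates less than a $\gamma$-fraction of the clauses.

If the formula is satisfiable, then $Z\ge Z_0$. If every assignment violates at least a $\gamma$-fraction of the clauses, then~\eqref{eq:marked} accounts for all colorings, so $Z\le Z_0q^{-n}$. As $Z_0$ is computable, approximating $Z$ within a factor smaller than $q^{n/2}$ distinguishes the two cases.

A sampler with error $1/2$ also distinguishes them, with one-sided error. Indeed, if the formula is satisfiable, then by~\eqref{eq:marked} its output yields an assignment violating less than a $\gamma$-fraction of the clauses with probability at least $1/2-q^{-n}$.

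For fixed $\Delta$ the instance has $m=O(n)$ edges, which proves part~(a). For part~(b), take $\Delta=\lceil(\log n)^3\rceil$ and let $q$ be the least even integer that is at least $\alpha\Delta$. Then $\rho$ tends to $(\alpha-1)/(1-\alpha/2)<1$, so $h=O(\log\Delta)$ and $m=n\Delta^{O(\log\Delta)}=n^{1+o(1)}$. In particular $\Delta\ge(\log m)^2$ for large $n$. This completes the proof of Theorem~\ref{thm:hard}.\qed

\section{Sampling Above the Threshold: Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

Fix $\epsilon$, let $\xi,\beta$ be given by Lemma~\ref{lem:max}, and put $K=8/\beta$. By considering the cases $|L(e)|\ge4\Delta$ and $|L(e)|<4\Delta$, we see that
\begin{equation}\label{eq:K}
A\ge\max\{\beta\Delta/2,\ |L(e)|-2\Delta\}\quad\text{implies}\quad A\ge|L(e)|/K .
\end{equation}
Note that $A_e\ge|L(e)|-2\Delta$ always holds. Theorem~\ref{thm:alg} rests on the following lemma.

\begin{lemma}\label{lem:key}
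There is a constant $C_1\ge1$, depending only on $\epsilon$, such that the following holds. Suppose $G$ has at most $m$ edges, maximum degree at most $\Delta$, multiplicity at most $\Delta/C_1$, and lists of size at least $(4/3+\epsilon)\Delta$, where $\Delta\ge C_1\log(3m)$. Then $\Omega\ne\emptyset$, and:
\begin{enumerate}[(a)]
\item $\mu(A_{uv}^\Lambda<\beta\Delta)\le\ee^{-\Delta/C_1}$ for all distinct $u,v$ and every set $\Lambda$ of at least $(4/3+\epsilon)\Delta$ colors;
\item $\Var_\mu f\le C_1\cD(f)+\ee^{-\Delta/C_1}\|f\|_\infty^2$ for every $f:\Omega\to\mathbb R$.
\end{enumerate}
\end{lemma}

The error term in~(b) allows for colorings from which the dynamics cannot move. In Section~\ref{sec:algorithm} we deduce the theorem from the lemma. In Section~\ref{sec:pi} we define the auxiliary distribution and state three lemmas about it, and in Section~\ref{sec:keyproof} we use them to prove Lemma~\ref{lem:key}. The three lemmas are proved in Sections~\ref{sec:smooth}--\ref{sec:good}.

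\subsection{The Algorithm}\label{sec:algorithm}

Order the edges as $e_1,\dots,e_m$. Let $G_i$ consist of all the vertices and the first $i$ edges, and let $Z_i$ and $\mu_i$ refer to $G_i$. Starting from the empty coloring, do the following for $i=1,\dots,m$.
\begin{enumerate}
\item Give $e_i$ a uniformly random available color. If there is none, report failure.
\item Run the Glauber dynamics on $G_i$ for $T$ steps.
\end{enumerate}

\paragraph{Mixing from a warm start.}
Lemma~\ref{lem:key} applies to every $G_i$. Suppose the dynamics on $G_i$ starts from a distribution with density $f\le M$ with respect to $\mu_i$. Let $v_t=\Var_{\mu_i}(\cP^tf)$. We have $\cP^2\preceq\cP$ and $\|\cP^tf\|_\infty\le M$, so part~(b) gives
\[
v_{t+1}\le v_t-\frac{\cD(\cP^tf)}m\le v_t-\frac{v_t-M^2\ee^{-\Delta/C_1}}{C_1m}.
\]
Hence the total variation distance from $\mu_i$ after $T$ steps is at most
\[
\sqrt{v_T}\le M\bigl(\ee^{-T/(C_1m)}+\ee^{-\Delta/C_1}\bigr)^{1/2}.
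\]

\paragraph{Sampling.}
Suppose round $i$ starts from an exact sample of $\mu_{i-1}$. By part~(a) and~\eqref{eq:K}, at least $|L(e_i)|/K$ colors are available for $e_i$, except with probability $\ee^{-\Delta/C_1}\le1/2$. Conditioned on this event, Step~1 produces each coloring of $G_i$ with probability at most $2K/(Z_{i-1}|L(e_i)|)\le2K/Z_i$. So Step~2 has a warm start with $M=2K$.

Markov kernels do not increase total variation distance, so the errors of the rounds add up. The final error is at most
\[
m\Bigl(\ee^{-\Delta/C_1}+2K\bigl(\ee^{-T/(C_1m)}+\ee^{-\Delta/C_1}\bigr)^{1/2}\Bigr).
\]
This is at most $\delta$ for a suitable $T=O(m\log(m/\delta))$, provided $C$ is large enough. This proves Theorem~\ref{thm:alg}(a).

\paragraph{Counting.}
We use the usual telescoping product~\cite{JVV}. We have $Z_0=1$ and $Z_i/Z_{i-1}=\ex_{\mu_{i-1}}A_{e_i}$. The variable $A_{e_i}/|L(e_i)|$ lies in $[0,1]$ and has mean at least $1/(2K)$. After enlarging $C$, we can run the sampler with error $\delta/(16Km)$. By Hoeffding's inequality, $O(m^2\delta^{-2}\log(3m))$ samples then estimate $Z_i/Z_{i-1}$ within a factor $1\pm\delta/(4m)$, with failure probability at most $1/(4m)$. Multiplying the estimates proves Theorem~\ref{thm:alg}(b).\qed

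\subsection{A Distribution on Partial Colorings}\label{sec:pi}

\paragraph{The parameters.}
From now on, constants in $O(\cdot)$ depend only on $\epsilon$. We choose $\theta$ small in terms of $\epsilon$, then $p$ small in terms of $\theta$, then $\eta$ small in terms of $p$, and finally $C_1\ge1/\eta$ large in terms of all of these. Thus the multiplicity of $G$ is at most $\eta\Delta$, and $\Delta$ is large. Put
\[
D_0=p\Delta/\theta,\qquad D=2\ee^{1/\theta^2}D_0,\qquad\zeta=D/\Delta .
\]
For fixed $\theta$ the number $\zeta$ is proportional to $p$. So we may assume that $p\le\theta$ and $\zeta^2\le\theta p$, and hence that
\begin{equation}\label{eq:param}
\zeta\le\theta,\qquad\zeta D\le\theta p\Delta,\qquad 1+\eta\Delta\le\theta p\Delta,\qquad D_0\ge2.
\end{equation}
We write $\kappa$ for a positive constant that may depend on $\epsilon,\theta,p$ and may decrease from line to line.

\paragraph{The weights.}
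Fix a smooth function $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let
\[
\psi_1(A)=\psi\Bigl(2-\frac A{\beta\Delta}\Bigr),\qquad\psi_2(d)=\psi\bigl(\theta^2\log(d/D_0)\bigr),\qquad\psi_2(0)=1.
\]
For a partial coloring $\tau$ and an edge $e=uv$, define
\[
\chi_e(\tau)=\one[e\in U]\,\psi_1(A_e)\,\psi_2(d_u)\,\psi_2(d_v).
\]
Call $\tau$ \emph{good} if $A_e\ge2\beta\Delta$ for all $e\in U$ and $d_u\le D_0$ for all $u$. In a good state, $\chi_e=1$ for every $e\in U$.

For $S\subseteq U$, let $Z_\tau(S)$ be the number of ways to extend $\tau$ to the edges of $S$. Let $\mathbf S$ contain each edge $e$ independently with probability $\chi_e(\tau)$. Each edge of $\mathbf S$ has more than $\beta\Delta$ available colors and meets at most $D<\beta\Delta$ uncolored edges, so $Z_\tau(\mathbf S)>0$. Define
\[
\Phi(\tau)=\ex_{\mathbf S}\log\frac{Z_\tau(\mathbf S)}{\prod_{e\in\mathbf S}|L(e)|},\qquad
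W(\tau)=\ee^{\Phi(\tau)}\prod_{e\in U}|L(e)|,\qquad
\pi(\tau)\propto p^{|U|}\,W(\tau).
\]
The distribution $\pi$ is used only in the analysis. Since $Z_\tau(U)\le Z_\tau(S)\prod_{e\in U\setminus S}|L(e)|$ for every $S$, we have
\begin{equation}\label{eq:dom}
Z_\tau(U)\le W(\tau)\quad\text{for all $\tau$, with equality if $\tau$ is good.}
\end{equation}

\paragraph{Three lemmas.}
The first lemma says that $\Phi$ is smooth at every state, good or not. In it, $x=(e,c)$ and $x'=(e',c')$ range over the pairs addable at $\tau$, and $e,e'$ range over distinct edges of $U$. A term with $\chi_e=0$ is read as $0$.

\begin{lemma}\label{lem:smooth}
For every partial coloring $\tau$:
\begin{enumerate}[(a)]
\item $\Phi(\tau+x)-\Phi(\tau)=-\chi_e\log(A_e/|L(e)|)+O(\theta)$.
\item There are numbers $a_{ee'}=a_{e'e}$, $a'_{xe'}$ and $a''_{xx'}=a''_{x'x}=O(1)$ such that, whenever $\tau+x+x'$ is a partial coloring,
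\[
\Phi(\tau+x+x')-\Phi(\tau+x)-\Phi(\tau+x')+\Phi(\tau)=a_{ee'}+a'_{xe'}+a'_{x'e}+a''_{xx'} .
\]
They satisfy
\[
\sum_{e'}|a_{ee'}|=O(\theta),\quad\sum_{e'}|a'_{xe'}|=O(\zeta),\quad\sum_x|a'_{xe'}|=O(D),\quad\sum_{x'}|a''_{xx'}|=O(\zeta D).
\]
\end{enumerate}
\end{lemma}

By part~(a) and~\eqref{eq:K}, the ratios $r_x=\pi(\tau+x)/\pi(\tau)$ satisfy
\begin{equation}\label{eq:rates}
r_x=\frac{1+O(\theta)}{\omega_e},\qquad\text{where}\quad
\omega_e=p|L(e)|\Bigl(\frac{A_e}{|L(e)|}\Bigr)^{\chi_e}\in\Bigl[\frac{p|L(e)|}K,\ p|L(e)|\Bigr].
\end{equation}

\begin{lemma}\label{lem:gap}
\begin{enumerate}[(a)]
\item $\Var_\pi f\le2\,\ex_\pi\sum_{x\in\tau}(f(\tau)-f(\tau-x))^2$ for every $f$.
\item Let $X$ be one of the variables $d_u$ or $A_{uv}^\Lambda$. For every $t>0$,
\[
\pi\bigl(|X-\ex_\pi X|\ge t\Delta\bigr)\le2\exp\bigl(-\tfrac12t\min\{t/4,\theta p\}\,\Delta\bigr).
\]
\end{enumerate}
\end{lemma}

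\begin{lemma}\label{lem:good}
We have $\pi(A_{uv}^\Lambda<2\beta\Delta)\le\ee^{-\kappa\Delta}$ for all distinct $u,v$ and every set $\Lambda$ of at least $(4/3+\epsilon)\Delta$ colors. Moreover, $\pi(\tau\text{ is not good})\le\ee^{-\kappa\Delta}$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:keyproof}

By Lemma~\ref{lem:good} a good state exists, and by~\eqref{eq:dom} it extends to a coloring. So $\Omega\neq\emptyset$. Draw $\sigma\sim\mu$, and obtain $\tau$ by uncoloring each edge independently with probability $p/(1+p)$. The law of $\tau$ is
\[
\hat\mu(\tau)\propto p^{|U|}Z_\tau(U),
\]
and given $\tau$, the coloring $\sigma$ is a uniform extension of $\tau$. By~\eqref{eq:dom}, the normalizing constant of $\hat\mu$ is at most that of $\pi$. Hence $\hat\mu(\tau)\ge\pi(\tau)$ for every good $\tau$, and Lemma~\ref{lem:good} gives
\begin{equation}\label{eq:tv}
\|\hat\mu-\pi\|_{\mathrm{TV}}\le\ee^{-\kappa\Delta}.
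\end{equation}

If $\tau$ is good, then $A_{uv}^\Lambda(\sigma)\ge A_{uv}^\Lambda(\tau)-2D_0$, and $2D_0<\beta\Delta$. So part~(a) follows from~\eqref{eq:tv} and Lemma~\ref{lem:good}.

For part~(b), assume $\|f\|_\infty\le1$. Put $\bar f(\tau)=\ex[f(\sigma)\mid\tau]$ if $\hat\mu(\tau)>0$, and $\bar f(\tau)=0$ otherwise. We apply Lemma~\ref{lem:gap}(a) to $\bar f$, and use~\eqref{eq:tv} on both sides, to get
\[
\Var_{\hat\mu}\bar f\le2\,\ex_{\hat\mu}\sum_{x\in\tau}(\bar f(\tau)-\bar f(\tau-x))^2+O(m\ee^{-\kappa\Delta}).
\]
For $x=(e,c)$ with $e\in U(\tau)$ we have $\hat\mu(\tau+x)=p^{-1}\hat\mu(\tau)\Pr(\sigma(e)=c\mid\tau)$. So the expectation on the right equals
\[
\frac1p\,\ex_{\hat\mu}\sum_{e\in U}\Var\bigl(\ex[f\mid\tau,\sigma(e)]\bigm|\tau\bigr).
\]
If $\tau$ is good, then each uncolored edge is adjacent to at most $2D_0$ others and has at least $2\beta\Delta\ge6D_0+1$ available colors. Thus Lemma~\ref{lem:easy} applies to the conditional law of $\sigma$. Using its second inequality and then its first,
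\begin{align*}
\Var_\mu f&=\ex\Var(f\mid\tau)+\Var_{\hat\mu}\bar f\\
&\le\Bigl(1+\frac4p\Bigr)\ex\bigl[\one[\tau\text{ is good}]\Var(f\mid\tau)\bigr]+O\Bigl(\frac mp\,\ee^{-\kappa\Delta}\Bigr)\\
&\le2\Bigl(1+\frac4p\Bigr)\cD(f)+O\Bigl(\frac mp\,\ee^{-\kappa\Delta}\Bigr).
\end{align*}
Since $\Delta\ge C_1\log(3m)$, this proves part~(b) for large $C_1$.\qed

\subsection{Proof of Lemma~\ref{lem:smooth}}\label{sec:smooth}

\paragraph{Splitting a move.}
The definition of $\Phi$ depends on $\tau$ only through the set $U$ and the set of colors \emph{blocked} (that is, not missing) at each vertex. We let these two pieces of data vary separately. Adding $x=(e,c)$ is then the composition of two commuting operations. The \emph{edge operation} $e$ removes $e$ from $U$. The \emph{pair operation} $x$ blocks $c$ at both ends of $e$. Write $\nabla_e$ and $\nabla_x$ for the corresponding difference operators.

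Fix $\tau$. A state is \emph{nearby} if it arises from $\tau$ by at most two edge operations and at most two pair operations. Let $\tau^e$ and $\tau^{ee'}$ be the results of applying the indicated edge operations. Then
\begin{equation}\label{eq:first}
\Phi(\tau+x)-\Phi(\tau)=\nabla_e\Phi(\tau)+\nabla_x\Phi(\tau^e),
\end{equation}
and the identity in part~(b) holds with
\[
a_{ee'}=\nabla_e\nabla_{e'}\Phi(\tau),\qquad a'_{xe'}=\nabla_x\nabla_{e'}\Phi(\tau^e),\qquad a''_{xx'}=\nabla_x\nabla_{x'}\Phi(\tau^{ee'}).
\]

Let $U^*$ be the set of edges $g=uv\in U(\tau)$ with $A_g(\tau)>\beta\Delta$ and $d_u(\tau),d_v(\tau)\le D$. In every nearby state, $\chi_g=0$ for $g\notin U^*$, and $A_g\ge|L(g)|/K$ for $g\in U^*$ by~\eqref{eq:K}. Every edge of $G$ meets at most $2D$ edges of $U^*$, and every edge of $U^*$ meets at most $2D$ edges of $U(\tau)$.

\paragraph{Expanding $\Phi$.}
Consider a nearby state and a set $S\subseteq U^*$. The number of extensions to $S$ is $\Xi(S)\prod_{g\in S}A_g$, where $\Xi(S)$ is the probability that independent uniform available colors on $S$ create no conflict. We expand the product of $1-\one[g,g'\text{ get the same color}]$ over adjacent $g,g'\in S$, and group the terms by connected components. This exhibits $\Xi(S)$ as a polymer partition function.

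A polymer is a pair $(F,c)$, where $F\subseteq S$ is connected in the line graph, $|F|\ge2$, and $c$ lies in the list of every edge of $F$. Two polymers are incompatible if their sets $F$ intersect. The weight is
\[
w(F,c)=\iota(F)\prod_{g\in F}\frac{I_{gc}}{A_g},
\]
where $I_{gc}$ indicates that $c$ is available for $g$, and $\iota(F)$ is the sum of $(-1)^{\#\text{edges}}$ over the connected spanning subgraphs of the line graph of $F$.

In all nearby states, $|w(F,c)|\le w_0(F,c):=|\iota(F)|\prod_{g\in F}K/|L(g)|$. By the two counting facts after Theorem~\ref{thm:cluster}, for $g\in U^*$ and $c\in L(g)$,
\[
\sum_{F\ni g}w_0(F,c)\,\ee^{2|F|}\le\frac{K\ee^2}{|L(g)|}\sum_{j\ge1}\Bigl(2\ee D\cdot\frac{K\ee^2}\Delta\Bigr)^j=\frac{O(\zeta)}{|L(g)|}.
\]
Summing over $c$ shows that Theorem~\ref{thm:cluster} applies with $\bar w=w_0\ee^{|F|}$ and $a=|F|$.

Regard a tuple $\Gamma=((F_i,c_i))_i$ of polymers in $U^*$ as the multiset of the $n_\Gamma=\sum_i|F_i|$ pairs $(g,c_i)$ with $g\in F_i$. Its \emph{support} is $\bigcup_iF_i$. With $w_\Gamma=|\varphi(\Gamma)|\prod_iw_0(F_i,c_i)$, the theorem gives
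\begin{equation}\label{eq:pinned}
\sum_{\Gamma\ni(g,c)}w_\Gamma\ee^{n_\Gamma}=\frac{O(\zeta)}{|L(g)|},\qquad
\sum_{\Gamma:\,g\in\operatorname{supp}\Gamma}w_\Gamma\ee^{n_\Gamma}=O(\zeta).
\end{equation}
Averaging the expansion of $\log\Xi(\mathbf S)$ over $\mathbf S$, we find that in every nearby state
\begin{equation}\label{eq:expansion}
\Phi=\sum_{g\in U^*}\chi_g\log\frac{A_g}{|L(g)|}
+\sum_\Gamma\pm w_\Gamma\prod_{g\in\operatorname{supp}\Gamma}\chi_g\prod_{(g,c)\in\Gamma}\frac{I_{gc}\,|L(g)|}{KA_g},
\end{equation}
where the signs do not depend on the state.

\paragraph{Differences of one term.}
We index the terms of both sums in~\eqref{eq:expansion} by $t$. The term of the first sum belonging to $g$ is a \emph{singleton}. It has support $\{g\}$, contains no pairs, and has $n_t=1$ and $w_t=\log K$. Every term equals $\pm w_tT_t$, where $T_t$ is a product of $O(n_t)$ factors with values in $[0,1]$. Each factor has one of the following forms, with $g$ in the support of $t$:
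\begin{enumerate}[(i)]
\item $\one[g\in U]$;
\item $\psi_2(d_u)$ for an endpoint $u$ of $g$;
\item $I_{gc}$ for a pair $(g,c)\in t$;
\item a function of $A_g$ whose first and second derivatives on $[|L(g)|/K,|L(g)|]$ are $O(|L(g)|^{-1})$ and $O(|L(g)|^{-2})$.
\end{enumerate}
The factor $\psi_1(A_g)$ has the form~(iv), because it is constant on that interval unless $|L(g)|=O(\Delta)$. The derivatives of $\psi_2$ vanish on $[0,D_0]$, and elsewhere $\psi_2'(d)=O(\theta^2/d)$ and $\psi_2''(d)=O(\theta^2/d^2)$.

For $e\in U(\tau)$ and an addable pair $x=(e,c)$, define
\[
s_t(e)=\sum_{g\in\operatorname{supp}t}\Bigl(\one[e=g]+\sum_{u\in e\cap g}\frac\theta{d_u(\tau)}\Bigr),\qquad
s_t(x)=\sum_{\substack{g\in\operatorname{supp}t\\ g\cap e\ne\emptyset}}\Bigl(\one[(g,c)\in t]+\frac{\one[c\in L(g)]}{|L(g)|}\Bigr).
\]
For two operations $o,o'$, let $J_t(o,o')=1$ if both are pair operations with the same color and the edge of $o'$ meets an edge of $\operatorname{supp}t$. Otherwise let $J_t(o,o')=0$.

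By inspection of (i)--(iv), among nearby states each factor has first difference $O(s_t(o))$ under $o$. Its second difference under distinct operations $o,o'$ is $O(s_t(o)s_t(o'))$, with one exception. If $o$ and $o'$ block the same color at $g$, a factor of the form~(iv) has second difference $O(1/|L(g)|)$, which is $O(s_t(o)J_t(o,o'))$. The product rule now gives
\begin{equation}\label{eq:product}
|\nabla_oT_t|=O\bigl(n_ts_t(o)\bigr),\qquad
|\nabla_o\nabla_{o'}T_t|=O\bigl(n_t^2\,s_t(o)\,(s_t(o')+J_t(o,o'))\bigr).
\end{equation}

\paragraph{Summing the terms.}
Exactly $d_u(\tau)$ edges of $U(\tau)$ contain $u$, and each edge in the support of $t$ meets at most $2D$ edges of $U(\tau)$. Hence
\begin{equation}\label{eq:sum1}
\sum_{e'}s_t(e')=O(n_t),\qquad\sum_{x'}s_t(x')=O(n_tD),\qquad\sum_{x'}J_t(x,x')=O(n_tD).
\end{equation}
We also claim that
\begin{equation}\label{eq:sum2}
\sum_tw_tn_t^3\,s_t(x)=O(\zeta),\qquad\sum_{t\ne\{e\}}w_tn_t^3\,s_t(e)=O(\theta),
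\end{equation}
where $\{e\}$ denotes the singleton of $e$, if it exists. For the first bound, the edge of $x$ meets at most $2D$ edges $g\in U^*$. Each of them contributes $O(1/\Delta)$ through its singleton, and $O(\zeta/\Delta)$ through the other terms by~\eqref{eq:pinned}. For the second bound, the singletons contribute $O(\theta)$, since at most $d_u(\tau)$ of them contain a given endpoint $u$ of $e$. The other terms contribute $O(\zeta)$ by~\eqref{eq:pinned}. Finally, the singleton $t=\{e\}$ has $s_t(e)=O(1)$ and $\sum_{e'\ne e}s_t(e')\le2\theta$.

The operation $e$ changes the singleton $\{e\}$ by exactly $-\chi_e\log(A_e/|L(e)|)$. By~\eqref{eq:product} and~\eqref{eq:sum2}, it changes the other terms by $O(\theta)$ in total. In the same way $\nabla_x\Phi=O(\zeta)$. With~\eqref{eq:first} this proves part~(a), and it also shows that $a''_{xx'}=O(1)$. Substituting~\eqref{eq:sum1} and~\eqref{eq:sum2} into~\eqref{eq:product} gives
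\begin{align*}
\sum_{e'}|a_{ee'}|&=O(\theta)+O\Bigl(\sum_{t\neq\{e\}}w_tn_t^3s_t(e)\Bigr)=O(\theta),&
\sum_{e'}|a'_{xe'}|&=O\Bigl(\sum_tw_tn_t^3s_t(x)\Bigr)=O(\zeta),\\
\sum_x|a'_{xe'}|&=O\Bigl(D\sum_tw_tn_t^3s_t(e')\Bigr)=O(D),&
\sum_{x'}|a''_{xx'}|&=O\Bigl(D\sum_tw_tn_t^3s_t(x)\Bigr)=O(\zeta D).
\end{align*}
This proves part~(b).\qed

\subsection{Proof of Lemma~\ref{lem:gap}}\label{sec:gap}

Let $X$ be as in part~(b), and let $|\lambda|\le\theta p$. We verify~\eqref{eq:curv} for the tilted distribution $\pi_\lambda\propto\pi\,\ee^{\lambda X}$. The case $\lambda=0$ then gives part~(a).

Adding a pair changes $X$ by at most $1$, so by~\eqref{eq:rates} the ratios of $\pi_\lambda$ satisfy $r_x=O(1/(p\Delta))$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\sum_{x,x'}(1-R_{xx'})z_xz_{x'}\ge-O(\theta p\Delta)\|z\|^2 .
\end{equation}

The second differences of $d_u$ vanish. Those of $A_{uv}^\Lambda$ are at most $1$ in absolute value, and vanish unless the two pairs have the same color and both touch $\{u,v\}$. We absorb $\lambda$ times these differences into $a''$. By~\eqref{eq:param}, we then have $\sum_{x'}|a''_{xx'}|=O(\theta p\Delta)$, and $R_{xx'}=\exp(a_{ee'}+a'_{xe'}+a'_{x'e}+a''_{xx'})$ whenever $\tau+x+x'$ is a partial coloring.

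For $e\ne e'$ put
\[
\bar a_{ee'}=\ee^{a_{ee'}}-1,\qquad\bar a'_{xe'}=\ee^{a_{ee'}}(\ee^{a'_{xe'}}-1),\qquad
E_{xx'}=\bar a_{ee'}+\bar a'_{xe'}+\bar a'_{x'e},
\]
and let these be $0$ for $e=e'$. The numbers $\bar a,\bar a'$ obey the same bounds as $a,a'$. Let $N_{xx'}=1$ if $x$ and $x'$ put the same color on distinct adjacent edges, and $N_{xx'}=0$ otherwise. Then
\begin{equation}\label{eq:decomp}
1-R_{xx'}=\one[e=e']-E_{xx'}+N_{xx'}+N_{xx'}E_{xx'}-E'_{xx'},
\end{equation}
where $E'$ is symmetric, vanishes unless $\tau+x+x'$ is a partial coloring with $e\neq e'$, and satisfies $|E'_{xx'}|=O(|a''_{xx'}|+|a'_{xe'}||a'_{x'e}|)$. We bound the quadratic forms of the terms in turn. Put $\bar z_e=\sum_cz_{(e,c)}$.

\begin{itemize}
\item The first term contributes $\|\bar z\|^2$.

\item By Schur's test, the second term contributes in absolute value at most
\[
O(\theta)\|\bar z\|^2+O(\sqrt{\zeta D})\|z\|\|\bar z\|\le\|\bar z\|^2+O(\zeta D)\|z\|^2 .
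\]

\item The matrix $N$ has one block for each color. Within a block, write $z_e$ for the entry of the edge $e$. Then
\[
0\le\sum_u\Bigl(\sum_{e\ni u}z_e\Bigr)^2=\sum_{e,e'}N_{ee'}z_ez_{e'}+2\sum_ez_e^2+\sum_{e\ne e'\text{ parallel}}z_ez_{e'} .
\]
As the multiplicity is at most $\eta\Delta$, the third term contributes at least $-(1+\eta\Delta)\|z\|^2$.

\item Given $x$ and $e'$, at most one $x'$ on $e'$ has $N_{xx'}=1$. So $(N_{xx'}\bar a_{ee'})$ has absolute row and column sums $O(\theta)$, while $(N_{xx'}\bar a'_{xe'})$ has absolute row sums $O(\zeta)$ and absolute column sums $O(D)$. Hence the fourth term has operator norm $O(\theta+\sqrt{\zeta D})=O(1+\zeta D)$.

\item The last term has absolute row sums $O(\theta p\Delta)+O(\zeta)\cdot O(D)$, and so has operator norm $O(\theta p\Delta+\zeta D)$.
\end{itemize}

Adding these bounds and using~\eqref{eq:param} proves~\eqref{eq:goal}. So Lemma~\ref{lem:bochner} applies to $\pi_\lambda$.

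Deleting a pair from $\tau$ changes $X$ by at most $1$, and at most $2\Delta$ pairs change it at all. Hence $\Var_{\pi_\lambda}X\le4\Delta$ for $|\lambda|\le\theta p$. This variance is the second derivative of $\log\ex_\pi\ee^{\lambda X}$, so $\log\ex_\pi\ee^{\lambda(X-\ex X)}\le2\Delta\lambda^2$ in the same range. Markov's inequality with $\lambda=\pm\min\{t/4,\theta p\}$ gives part~(b).\qed

\subsection{Proof of Lemma~\ref{lem:good}}\label{sec:good}

We show that $\pi$ yields a solution of the mean-field equations~\eqref{eq:mf}. All probabilities and expectations here are under $\pi$. We write $o(1)$ for a quantity that can be made arbitrarily small, with $\theta$ and $p$ fixed, by taking $\eta$ small and $\Delta$ large.

\paragraph{The law of one edge.}
Let $\tau_e$ be $\tau$ with the edge $e=uv$ uncolored, and put $B_e=A_e(\tau_e)+\omega_e(\tau_e)\ge p\Delta/K$. By~\eqref{eq:rates}, for each color $c$ available for $e$ in $\tau_e$,
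\begin{equation}\label{eq:oneedge}
\Pr\bigl((e,c)\in\tau\mid\tau_e\bigr)=\frac{1+O(\theta)}{B_e},\qquad
\Pr\bigl(e\in U\mid\tau_e\bigr)=(1+O(\theta))\frac{\omega_e(\tau_e)}{B_e}.
\end{equation}
The variable $B_e$ is the value at $(A_e,d_u,d_v)(\tau_e)$ of the function
\[
(A,d,d')\longmapsto A+p|L(e)|\Bigl(\frac A{|L(e)|}\Bigr)^{\psi_1(A)\psi_2(d)\psi_2(d')}.
\]
On the region $\max\{0,|L(e)|-2\Delta\}\le A\le|L(e)|$, $d,d'\ge0$, the logarithm of this function is $O(1/(p\Delta))$-Lipschitz. This follows from~\eqref{eq:K} and the bounds $\psi_1'=O(1/\Delta)$ and $\psi_2'=O(\theta^2/D_0)$.

Let $b_e$ be the value of the function at $(\ex A_e,\ex d_u,\ex d_v)$. Passing from $\tau$ to $\tau_e$ changes each argument by at most $1$. So Lemma~\ref{lem:gap}(b) shows that
\begin{equation}\label{eq:be}
b_e\ge\max\{\ex A_e,\ p\Delta/K\},\qquad B_e=(1+O(\theta))\,b_e\ \text{ except with probability }\ee^{-\kappa\Delta}.
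\end{equation}

\paragraph{Missing colors are nearly independent.}
Let $M_{uc}$ indicate that $c$ is missing at $u$. Define
\[
Y_{uc}=\sum_{g=uw:\ c\in L(g)}\frac{M_{wc}}{b_g},\qquad h_{uc}=\ex Y_{uc},\qquad y_{uc}=\frac1{1+h_{uc}}.
\]
By~\eqref{eq:be} we have $h_{uc}\le K/p$, so $y_{uc}\ge p/(2K)$.

Let $m_w$ be the number of edges joining $u$ and $w$, with $m_u=0$. Deleting a pair $(ww',c)$ from $\tau$ changes $Y_{uc}$ by at most $(m_w+m_{w'})K/(p\Delta)$, and deleting a pair of another color does not change it. The edges of color $c$ form a matching, and $\sum_wm_w^2\le\eta\Delta^2$. So Lemma~\ref{lem:gap}(a) gives
\begin{equation}\label{eq:varY}
\Var Y_{uc}=O(\eta/p^2)=o(1).
\end{equation}

Now let $M$ be either the constant $1$ or $M_{vc}$ for some $v\ne u$. Consider an edge $g=uw$ with $c\in L(g)$ and, in the second case, $w\ne v$. Then $M$ is determined by $\tau_g$. The indicator that $c$ is available for $g$ in $\tau_g$ equals $M_{uc}M_{wc}+\one[(g,c)\in\tau]$, and $\Pr((g,c)\in\tau)=O(1/(p\Delta))$. Hence~\eqref{eq:oneedge} and~\eqref{eq:be} give
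\[
\ex\bigl[M\,\one[(g,c)\in\tau]\bigr]=(1+O(\theta))\frac{\ex[M\,M_{uc}M_{wc}]}{b_g}+\frac{o(1)}\Delta .
\]
For each of the at most $\eta\Delta$ excluded edges, the left side and the main term on the right are both $O(1/(p\Delta))$. Summing over all edges $g$ at $u$ with $c\in L(g)$, and then using~\eqref{eq:varY}, we get
\[
\ex[M(1-M_{uc})]=(1+O(\theta))\,\ex[M\,M_{uc}Y_{uc}]+o(1)=(1+O(\theta))\,h_{uc}\,\ex[M\,M_{uc}]+o(1).
\]
That is, $\ex[M\,M_{uc}]=(1+O(\theta))\,y_{uc}\,\ex M+o(1)$. As all the $y_{uc}$ are at least $p/(2K)$, the additive error can be absorbed into the multiplicative one. Applying this first with $M=1$ and then with $M=M_{vc}$, we obtain
\begin{equation}\label{eq:factor}
\ex M_{uc}=(1+O(\theta))\,y_{uc},\qquad\ex[M_{uc}M_{vc}]=(1+O(\theta))\,y_{uc}y_{vc}.
\end{equation}

\paragraph{Applying the maximum principle.}
Define $\nu_{ec}$ from $y$ and $b$ as in Lemma~\ref{lem:max}. By~\eqref{eq:be} and~\eqref{eq:factor},
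\[
\sum_c\nu_{ec}=(1+O(\theta))\frac{\ex A_e}{b_e}\le1+O(\theta),\qquad
1-y_{uc}=y_{uc}h_{uc}=(1+O(\theta))\sum_{e\ni u}\nu_{ec}.
\]
So~\eqref{eq:mf} holds when $\theta$ is small in terms of $\epsilon$. Lemma~\ref{lem:max} and~\eqref{eq:factor} now give $\ex A_{uv}^\Lambda\ge3\beta\Delta$ whenever $|\Lambda|\ge(4/3+\epsilon)\Delta$. The first claim follows from Lemma~\ref{lem:gap}(b).

In particular, each edge $e$ has $A_e\ge2\beta\Delta$ except with probability $\ee^{-\kappa\Delta}$. In that case $B_e\ge|L(e)|/K$ by~\eqref{eq:K}, while $\omega_e\le p|L(e)|$ always. So~\eqref{eq:oneedge} gives $\Pr(e\in U)=O(p)$. Hence $\ex d_u=O(p\Delta)\le D_0/2$, and Lemma~\ref{lem:gap}(b) gives $d_u\le D_0$ except with probability $\ee^{-\kappa\Delta}$.

Finally, we take a union bound over the edges and the at most $2m$ non-isolated vertices. Since $\Delta\ge C_1\log(3m)$, this proves the second claim, and with it Theorem~\ref{thm:alg}.\qed

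\end{document}
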